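\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{pr}{Proposition}
\newtheorem{re}{Remark}

\def\R{{\mathbb R}}
\def\E{\mathbb{E}}
\def\e{\varepsilon}
\def\sym{{\rm sym}}
\def\unc{{\rm unc}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\qed}{\hfill\vrule height6pt width6pt depth0pt}
\def\endpf{\qed\medskip}

\title{Symmetric and unconditional subspaces of\\ finite dimensional normed
spaces\thanks{AMS subject classification: 46B07, 46B09, 46B20.\
Key words: symmetric basis, unconditional basis, $\ell_\infty^n$, selectors.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $n$-dimensional normed space has a subspace of dimension
$n^{c/\log\log n}$ with an almost symmetric basis, and that this is best possible
up to the value of $c$. In particular, no power of $n$ can be guaranteed.
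Unconditional bases behave differently. There is always a subspace of dimension
$\sqrt n$ with unconditional constant $O(\log^4 n)$, where the exponent $1/2$ is
optimal, and one of dimension $n^{c/\log\log\log n}$ with an almost unconditional
basis.
\end{abstract}

\section{Introduction}

How large a subspace with a symmetric, or at least an unconditional, basis must an
$n$-dimensional normed space contain? This question goes back to Amir and Milman
\cite{am}. Recall that a sequence $z_1,\dots,z_k$ of nonzero vectors is
\emph{$K$-symmetric} if
\[
\Big\|\sum_{i=1}^k\e_ia_{\pi(i)}z_i\Big\|\le K\Big\|\sum_{i=1}^ka_iz_i\Big\|
\]
for all scalars $a_i$, signs $\e_i$ and permutations $\pi$. It is
\emph{$K$-unconditional} if this holds when $\pi$ is the identity. Let $\sym(n,K)$
be the largest $k$ such that every $n$-dimensional normed space contains a
$K$-symmetric sequence of length $k$, and define $\unc(n,K)$ in the same way.
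Throughout, spaces are real and logarithms are natural.

Milman's version of Dvoretzky's theorem gives $\sym(n,1+\eta)\ge c(\eta)\log n$.
Under assumptions on the cotype, or on the growth of sums of the given vectors,
Amir and Milman found symmetric sequences whose length is a power of $n$. Estimates
of this kind were sharpened by Gowers \cite{g1,g2}. Without assumptions, the best
lower bound we know of, for either quantity, is $\exp(c(\eta)\sqrt{\log n})$. It is
due to Alon and Milman \cite{alm}, who showed that every $n$-dimensional space
contains a $(1+\eta)$-copy of $\ell_2^k$ or of $\ell_\infty^k$ with $k$ of this
size. These two spaces cannot give more, as $\ell_q^n$ with $q=\sqrt{\log n}$ shows.
In the other direction, Figiel and Johnson \cite{fj} proved that for fixed $K$ both
quantities are $O(\sqrt n)$.

One can come close to $\sqrt n$ in subspaces of $\ell_\infty^N$ when $N$ is not too
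large. Following \cite{fj} and Bourgain \cite{b}, and motivated by Pisier's
dichotomy problem, Schechtman and Tomczak-Jaegermann \cite{st} found in every
$n$-dimensional subspace of $\ell_\infty^N$ a $(1+\eta)$-copy of $\ell_\infty^k$
with $k=c\eta^2\sqrt n/(\log N\log\log N)$. This says nothing once
$\log N\ge\sqrt n$, whereas a general space requires $\log N$ to be of order $n$.

Our main result determines the order of $\log\sym(n,K)$. The Alon--Milman bound
turns out to be far from the truth, but the truth is not a power of $n$.

\begin{thm}\label{thm:sym}
Let $0<\eta<1$. For all $n\ge n_0(\eta)$,
\[
n^{\frac1{13\log\log n}}\le\sym(n,1+\eta)\le\sym\big(n,e^{\sqrt{\log n}}\big)\le
n^{\frac{17}{\log\log n}}.
\]
\end{thm}

The upper bound holds already for an explicit space with a $1$-unconditional basis.
We have not tried to optimize the constants $13$ and $17$.

If we ask only for unconditionality, and accept logarithmic factors, the dimension
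$\sqrt n$ of \cite{fj,st} can be reached in every space.

\begin{thm}\label{thm:unc}
There are absolute constants $c,C>0$ such that, for $n\ge2$ and $1\le k\le n$, every
$n$-dimensional normed space contains a $K$-unconditional sequence of length $k$
with
\[
K\le C(\log n)^4\max\{1,k/\sqrt n\},
\]
while in some $n$-dimensional space every $K$-unconditional sequence of length $k$
has $K\ge ck/\sqrt n$.
\end{thm}

The second assertion is essentially in \cite{fj}; we include a short proof. Our last
result shows that, even with constant $1+\eta$, the guaranteed length of
unconditional sequences exceeds every fixed power of that of symmetric ones.

\begin{thm}\label{thm:triple}
Let $0<\eta<1$. For all $n\ge n_0(\eta)$,
\[
\unc(n,1+\eta)\ge n^{\frac1{13\log\log\log n}}.
\]
\end{thm}

We do not know whether Theorem \ref{thm:triple} is sharp; see Remark \ref{re:open}.

As in \cite{b,st}, we start from vectors with an upper $\ell_2$ estimate and select
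from them at random. Applying concentration of measure to random blocks is the
method of \cite{am,g1,g2}. The blocking argument is that of James \cite{j}, and the
use of the Gin\'e--Zinn inequality follows Talagrand's proof \cite{t1} of the
Alon--Milman theorem. The new point in the lower bound of Theorem \ref{thm:sym} is
that, whenever concentration fails, one can take the square root of the distance to
$\ell_\infty$ while dividing the number of vectors only by a power of the desired
length $k$. The example shows that the $\log\log n$ repetitions of this step are
really needed. In the proof of Theorem \ref{thm:unc}, the repeated passage to a
smaller exceptional set was suggested by the fragmentation arguments of
\cite{alwz,pp}.

\section{Proofs}

From now on $\e_l$ denote independent symmetric random signs, and $c,C$ denote
positive absolute constants. For a finite family $(y_l)_{l\in I}$ in a normed space
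$X$ and $A\subset I$, put
\[
\Phi(A)=\max_{\pm}\Big\|\sum_{l\in A}\pm y_l\Big\|
=\sup_{f\in B_{X^*}}\sum_{l\in A}|f(y_l)|,
\qquad M(A)=\E\Big\|\sum_{l\in A}\e_ly_l\Big\|.
\]
Both increase with $A$. The family is an \emph{$(m,D)$-system} if $|I|\ge m$,
$\|y_l\|\ge1$ for all $l$, and $\Phi(I)\le D$. Suppose that $S_1,\dots,S_r$ are
disjoint subsets of $A$ with $\Phi(S_j)\ge w>0$. Choose on each $S_j$ a signed sum
of maximal norm and divide it by $w$. This gives an $(r,\Phi(A)/w)$-system, which we
say is obtained by \emph{blocking}.

We shall use the following known facts.

\medskip\noindent
{\bf (A)} (Bourgain--Szarek \cite{bs}) For an absolute constant $C_0$, every
$n$-dimensional normed space contains vectors $x_1,\dots,x_N$, $n/2\le N\le n$, such
that for all scalars
\begin{equation}\label{eq:dr}
\max_i|a_i|\le\Big\|\sum_{i=1}^Na_ix_i\Big\|\le C_0\Big(\sum_{i=1}^Na_i^2\Big)^{1/2}.
\end{equation}
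In particular, $\sum_if(x_i)^2\le C_0^2$ and $\sum_i|f(x_i)|\le C_0\sqrt N$ for
$f\in B_{X^*}$.

\medskip\noindent
{\bf (B)} (Milman, see \cite{ms}) If (\ref{eq:dr}) holds and the span of the $x_i$
contains no $(1+\eta)$-copy of $\ell_2^k$, then
\begin{equation}\label{eq:dvor}
\E\Big\|\sum_{i=1}^N\e_ix_i\Big\|\le C(\eta)\sqrt k.
\end{equation}
(The usual statement is for Gaussian averages, which dominate Rademacher averages
up to the factor $\sqrt{\pi/2}$.)

\medskip\noindent
{\bf (C)} (Gin\'e--Zinn \cite{gz}) Let $T$ contain each $l\in I$ independently with
probability $\delta$. Symmetrization and the contraction principle
\cite[Lemma 6.3 and Theorem 4.12]{lt} give
$\E\Phi(T)\le\delta\Phi(I)+4\E M(T)$. If $\delta|I|\ge8$, the inequalities of Markov
and Chebyshev therefore provide $J\subset I$ with
\begin{equation}\label{eq:gz}
|J|\ge\delta|I|/2\quad\mbox{and}\quad\Phi(J)\le4\delta\Phi(I)+16\,\E M(T).
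\end{equation}

\noindent
{\bf (D)} (Talagrand \cite{t2}, see also \cite{l}) Let $\xi=(\xi_l)_{l\in I}$ have
independent coordinates in $[-1,1]$, and let $F$ be convex and $\beta$-Lipschitz for
the Euclidean norm. Then ${\rm Prob}(|F(\xi)-\E F(\xi)|>t\beta)\le Ce^{-ct^2}$ for
all $t>0$.

\medskip
The theorems rest on three propositions.

\begin{pr}\label{pr:systems}
Let $0<\eta<1$ and $\Lambda=21/\eta$. There are $k_0$ and $p$, depending only on
$\eta$, such that the following hold for every integer $k\ge k_0$ and every normed
space $X$.

{\rm(i)} If $4\le D\le k$ and $X$ contains an $(m,D)$-system with
$m\ge k^{6\log\log D+p}$, then $X$ contains a $(1+\eta)$-symmetric sequence of
length $k$.

{\rm(ii)} If $X$ contains a $U$-unconditional $(m,k)$-system with $m\ge k^5$, then
$X$ contains either a $(1+\eta)$-unconditional sequence of length $k$ or an
$(m/k^5,2\Lambda U)$-system.
\end{pr}

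\begin{pr}\label{pr:subset}
Let $x_1,\dots,x_N$ satisfy (\ref{eq:dr}), where $N$ exceeds an absolute constant,
and let $k$ be a real number with $\sqrt N\le k\le N$. There is
$T\subset\{1,\dots,N\}$ with $|T|\ge k/2$ such that $(x_i)_{i\in T}$ is
$C(\log N)^4k/\sqrt N$-unconditional.
\end{pr}

\begin{pr}\label{pr:example}
Let $b\ge d\ge2$ be integers, let $q_j=2^{d+3-j}$, and let
\[
X=\ell_{q_1}^b\big(\ell_{q_2}^b(\cdots(\ell_{q_d}^b)\cdots)\big).
\]
If $2K^2\log(2b^d)\le\sqrt b$ and $X$ contains a $K$-symmetric sequence of length
$2b^8$, then $K\ge b^{1/q_1}/(2d+2)$.
\end{pr}

We derive the theorems first.

\medskip\noindent
{\bf Proof of Theorem \ref{thm:sym}:} Let $\dim X=n$ with $n$ large, and put
$k=\lceil n^{1/(13\log\log n)}\rceil$. Suppose that $X$ has no $(1+\eta)$-symmetric
sequence of length $k$. Then the vectors given by (A) satisfy (\ref{eq:dvor}).
Applying (\ref{eq:gz}) to them with $\delta=N^{-1/2}$, we get a set $J$ with
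\[
|J|\ge\sqrt n/3\quad\mbox{and}\quad\Phi(J)\le4C_0+16C(\eta)\sqrt k\le k.
\]
So $X$ contains a $(\sqrt n/3,k)$-system. Since
$k^{6\log\log k+p}\le n^{6/13+o(1)}$, this contradicts
Proposition \ref{pr:systems}(i).

For the upper bound take $d=\lfloor\frac12\log\log n\rfloor$,
$b=\lceil n^{1/d}\rceil$ and $K=e^{\sqrt{\log n}}$. Then
$\log b\ge2\log n/\log\log n$ and $q_1=2^{d+2}\le4(\log n)^{0.35}$. Hence, for large
$n$,
\[
b\ge d,\qquad 2K^2\log(2b^d)\le\sqrt b,\qquad b^{1/q_1}/(2d+2)>K.
\]
The space of Proposition \ref{pr:example} has dimension $b^d\ge n$, and it contains
no $K$-symmetric sequence of length $2b^8=n^{(16+o(1))/\log\log n}$. Neither does
the span of $n$ of its coordinate vectors.
\endpf

\noindent
{\bf Proof of Theorem \ref{thm:unc}:} By John's theorem, any $k$-dimensional
subspace has a $\sqrt k$-unconditional basis. This proves the first assertion when
$n$ is bounded or $k>n/4$. Otherwise use (A) and Proposition \ref{pr:subset}, with
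$\max\{2k,\sqrt N\}$ in place of $k$.

For the second assertion, Kashin's theorem \cite{k} gives an $n$-dimensional
subspace $X$ of $\ell_\infty^{2n}$ on which $\|x\|_1\ge c_1\sqrt n\|x\|_2$, with
$c_1>0$ absolute. Let $z_1,\dots,z_k\in X$ be $K$-unconditional and normalized by
$\|z_i\|_2=1$, and let $E$ be their span. If $\|\sum a_iz_i\|_\infty\le1$, then
$\sum_i|a_iz_i(j)|\le K$ for each coordinate $j$. Summing over $j$ gives
$\sum|a_i|\le2K\sqrt n/c_1$. By Hadamard's inequality, the $k$-dimensional volume of
$E\cap[-1,1]^{2n}$ is thus at most $(2K\sqrt n/c_1)^k2^k/k!$. By Vaaler's theorem
\cite{v} it is at least $2^k$. Hence $K\ge c_1k/(2e\sqrt n)$.
\endpf

\noindent
{\bf Proof of Theorem \ref{thm:triple}:} Let $\dim X=n$ with $n$ large, and put
$k=\lceil n^{1/(13\log\log\log n)}\rceil$. Suppose that $X$ has no
$(1+\eta)$-unconditional sequence of length $k$. Again the vectors given by (A)
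satisfy (\ref{eq:dvor}). By Proposition \ref{pr:subset}, there is $T$ with
$|T|\ge\sqrt n/3$ such that $(x_i)_{i\in T}$ is $U$-unconditional, where
$U=C(\log n)^4$. Therefore
\[
\Phi(T)\le UM(T)\le UC(\eta)\sqrt k\le k.
\]
Proposition \ref{pr:systems}(ii) now yields a $(\sqrt n/(3k^5),D)$-system with
$D=(\log n)^5\le k$. Since $k^{6\log\log D+p+5}=n^{6/13+o(1)}$, this contradicts
Proposition \ref{pr:systems}(i).
\endpf

Both parts of Proposition \ref{pr:systems} use the next lemma. It says that random
blocks behave well unless a short signed sum is about as large as a whole block.

\begin{lm}\label{lm:conc}
Let $0<\eta<1$, $\Lambda=21/\eta$, $k\ge k_0(\eta)$ and $w\ge1$. Suppose that
$\Phi(I)\le k$, and that $\Phi(S)\le w$ for all $S\subset I$ with $|S|\le k^3$. Let
$\sigma(l)$, $l\in I$, be independent (possibly constant) random elements of
$\{1,\dots,k\}$, independent of the signs, and put
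\[
z_i=\sum_{l:\,\sigma(l)=i}\e_ly_l .
\]
If $\E\|z_i\|\ge\Lambda w$ for all $i$, then some realization of $z_1,\dots,z_k$ is
$(1+\eta)$-unconditional. If in addition each $\sigma(l)$ is uniformly distributed,
then some realization is $(1+\eta)$-symmetric.
\end{lm}

\noindent
{\bf Proof:} For $f\in B_{X^*}$, fewer than $k^3$ indices satisfy $|f(y_l)|>w/k^3$,
so the sum of $|f(y_l)|$ over these indices is at most $w$. Put $\tilde f_l=0$ for
these indices, and $\tilde f_l=f(y_l)$ for the others. Then
\[
\sum_l\tilde f_l^{\,2}\le\frac w{k^3}\,\Phi(I)\le\frac{w^2}{k^2}.
\]
Thus $F(t)=\sup_{f\in B_{X^*}}\sum_l\tilde f_lt_l$ is convex and $(w/k)$-Lipschitz
on $\R^I$. On $[-1,1]^I$ it differs from $\|\sum_lt_ly_l\|$ by at most $w$.

For $a\in\R^k$ put $\tn a=\E\|\sum a_iz_i\|$. This is invariant under changes of
signs, and also under permutations if the $\sigma(l)$ are uniform. By the sign
invariance and convexity, $\tn a\ge\Lambda w\max|a_i|$. Fix $a$ with
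$\tn a=\Lambda w$. The variables $\xi_l=\e_la_{\sigma(l)}$ are independent and lie in
$[-1,1]$, and $\sum a_iz_i=\sum\xi_ly_l$. By (D) with $t=k$, outside an event of
probability $Ce^{-ck^2}$ we have
\begin{equation}\label{eq:conc}
\Big|\,\Big\|\sum a_iz_i\Big\|-\tn a\,\Big|\le3w=\alpha\tn a,
\qquad\mbox{where }\alpha=\eta/7.
\end{equation}
The unit sphere of $\tn\cdot$ has an $\alpha$-net with at most $(3/\alpha)^k$ points.
For $k\ge k_0(\eta)$, some realization satisfies (\ref{eq:conc}) on this net
multiplied by $\Lambda w$. The usual successive approximation then gives
\[
\frac{1-3\alpha}{1-\alpha}\tn a\le\Big\|\sum a_iz_i\Big\|\le
\frac{1+\alpha}{1-\alpha}\tn a\quad\mbox{for all }a\in\R^k,
\]
and $(1+\alpha)/(1-3\alpha)\le1+\eta$.
\endpf

\noindent
{\bf Proof of Proposition \ref{pr:systems}:} (i) Assume that $X$ has no
$(1+\eta)$-symmetric sequence of length $k$. We claim that if $X$ contains an
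$(m,D)$-system with $m\ge k^4$ and $D\le k$, then it contains an $(m/k^4,D')$-system
with
\begin{equation}\label{eq:step}
D'=\min\{D,\sqrt{20\Lambda D}\}.
\end{equation}

Let $(y_l)_{l\in I}$ be the given system, and put
$r=\lfloor|I|/(2k^3)\rfloor\ge m/k^4$. Choose $S_1,\dots,S_r$ successively, so that
$S_j$ maximizes $\Phi$ among the subsets of $I\setminus(S_1\cup\dots\cup S_{j-1})$
with at most $k^3$ elements. Put $w=\Phi(S_r)\ge1$. Since $\Phi(S_j)\ge w$ for all
$j$, blocking gives an $(m/k^4,D/w)$-system.

The remaining set $I'=I\setminus\bigcup S_j$ has at least $|I|/2$ elements, and
$\Phi(S)\le w$ for all $S\subset I'$ with $|S|\le k^3$. Apply Lemma \ref{lm:conc} to
$I'$ with uniformly distributed $\sigma(l)$. All the $\E\|z_i\|$ are equal to
$\E M(T)$, where $T$ contains each element of $I'$ independently with probability
$1/k$. Our assumption forces $\E M(T)<\Lambda w$. By (\ref{eq:gz}) there is
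$J\subset I'$ with
\[
|J|\ge\frac m{4k}\ge\frac m{k^4}\quad\mbox{and}\quad
\Phi(J)\le\frac{4D}k+16\Lambda w\le20\Lambda w.
\]
We now have two systems of at least $m/k^4$ vectors, with constants $D/w$ and
$\Phi(J)$. Both constants are at most $D$, and their product is at most
$20\Lambda D$. This proves the claim.

Choose an integer $p_0\ge1$ with $(1+\eta/3)^{p_0}\ge40\Lambda$, and put $p=p_0+7$.
Start from the system in the hypothesis and apply the claim
$j=\lceil\log_2\log_2D\rceil$ times. This is possible because
$4j\le6\log\log D+7$, and at least $k^{p_0}$ vectors remain at the end. By
(\ref{eq:step}), the constant after $i$ steps is at most $20\Lambda D^{2^{-i}}$. So
we arrive at a $(k^{p_0},40\Lambda)$-system.

It remains to apply James' argument. Given a $(k^i,(1+\eta/3)^i)$-system with $i>1$,
split $k^i$ of its vectors into groups of size $k$. Either one group is a
$(k,1+\eta/3)$-system, or blocking gives a $(k^{i-1},(1+\eta/3)^{i-1})$-system. Hence
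$X$ contains a $(k,1+\eta/3)$-system $u_1,\dots,u_k$. If $|a_j|=\max|a_i|=1$, then
$\|\sum a_iu_i\|\le1+\eta/3$ and
\[
\Big\|\sum a_iu_i\Big\|\ge2\|u_j\|-\Big\|a_ju_j-\sum_{i\ne j}a_iu_i\Big\|\ge1-\eta/3.
\]
Thus $u_1,\dots,u_k$ is $(1+\eta)$-symmetric, a contradiction.

\smallskip
(ii) We may assume that $|I|=m$. Put $r=\lceil m/k^5\rceil$. We construct pairs
$(J,w)$, with $J\subset I$, such that
\begin{equation}\label{eq:inv}
\Phi(S)\le w\quad\mbox{for all }S\subset J\mbox{ with }|S|\le k^3,
\end{equation}
starting from $(I,k)$. Given $(J,w)$, take a maximal family of disjoint sets
$S\subset J$ with $|S|\le k^3$ and $\Phi(S)>w/2$. If it has at least $kr$ members,
stop. Otherwise delete its members from $J$ and halve $w$. This preserves
(\ref{eq:inv}) and removes at most $k^4r\le2m/k$ indices.

For large $k$, the set $J$ is still nonempty after $\lceil\log_2k\rceil+1$ such
deletions. At that point we would have $w<1$, which is incompatible with
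(\ref{eq:inv}). So the process stops, and it does so with $w\ge1$.

Split $kr$ members of the final family into $k$ groups of $r$ sets each, and let
$A_1,\dots,A_k$ be the unions of the groups. If $M(A_i)\ge\Lambda w$ for all $i$,
apply Lemma \ref{lm:conc} to $\bigcup A_i$, with $\sigma(l)=i$ on $A_i$. It gives a
$(1+\eta)$-unconditional sequence of length $k$. Otherwise
$\Phi(A_i)\le UM(A_i)<U\Lambda w$ for some $i$, and blocking the $r$ sets of that
group gives an $(r,2\Lambda U)$-system.
\endpf

\noindent
{\bf Proof of Proposition \ref{pr:subset}:} Put
\[
L=\lceil\log N\rceil,\qquad\gamma=1-\frac1L,\qquad B=60L,\qquad\delta=\frac kN,
\]
and let $T$ contain each $i\le N$ independently with probability $\delta$. By
Chebyshev's inequality, $k/2\le|T|\le2k$ with probability $1-o(1)$.

Let $S\subset\{1,\dots,N\}$ have cardinality $s$, where $1\le s\le2k$. Take an
$L^{-2}$-net in the dual sphere of ${\rm span}\{x_i:i\in S\}$ and extend its elements
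by the Hahn--Banach theorem. We get a set $G_S\subset B_{X^*}$ with
$|G_S|\le(3L^2)^s$ and
\begin{equation}\label{eq:net}
\max_{g\in G_S}g(x)\ge(1-L^{-2})\|x\|\quad\mbox{for }x\in{\rm span}\{x_i:i\in S\}.
\end{equation}
For $g\in G_S$ put
\[
h_s=\frac{C_0Bk}{s\sqrt N},\qquad H=H_{S,g}=\{i\notin S:|g(x_i)|>h_s\}.
\]
These objects do not depend on $T$. We show that, with positive probability,
$k/2\le|T|\le2k$ and every nonempty $S\subset T$ and every $g\in G_S$ satisfy
\begin{equation}\label{eq:large}
|T\cap H|<\gamma s
\end{equation}
and
\begin{equation}\label{eq:small}
\sum_{i\in T\setminus(S\cup H)}|g(x_i)|\le R:=122\,C_0L^2k/\sqrt N.
\end{equation}

For a fixed pair $(S,g)$, both conditions are independent of the event $S\subset T$.
The expected number of pairs with $|S|=s$ and $S\subset T$ is at most
\begin{equation}\label{eq:pairs}
\binom Ns\delta^s(3L^2)^s\le\Big(\frac{3eL^2k}s\Big)^s.
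\end{equation}
By (\ref{eq:dr}), $|H|\le C_0^2/h_s^2$, so $\delta|H|\le s^2/(B^2k)$. Put
$u=\lceil\gamma s\rceil\ge s/2$ and $\kappa=2es/(B^2k)$. For large $N$ we have
$N^{-2}\le\kappa\le1$, and hence $\kappa^{-1/L}\le e^2$. The probability that
(\ref{eq:large}) fails is therefore at most
\[
\binom{|H|}u\delta^u\le\Big(\frac{e\delta|H|}u\Big)^u\le\kappa^{\gamma s}\le
(e^2\kappa)^s.
\]
The product of this with (\ref{eq:pairs}) is at most $(6e^4L^2/B^2)^s\le10^{-s}$.

For $i\notin S\cup H$, the numbers $\beta_i=|g(x_i)|/h_s$ lie in $[0,1]$, so
$\E\exp(\sum_{i\in T}\beta_i)\le\exp(2\delta\sum_i\beta_i)$, where both sums run over
such indices only. Also $\sum_i|g(x_i)|\le C_0\sqrt N$. By Markov's inequality, the
left side of (\ref{eq:small}) exceeds
\[
2\delta C_0\sqrt N+2sLh_s=(2+120L^2)\,C_0k/\sqrt N\le R
\]
with probability at most $e^{-2sL}\le N^{-2s}$. For large $N$, the product of this
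with (\ref{eq:pairs}) is again at most $10^{-s}$. Summing over $s$, the total
probability of failure is at most $2/9+o(1)$. Fix a set $T$ with all the stated
properties.

Let $x=\sum_{i\in T}a_ix_i$ have norm one, so that $|a_i|\le1$ by (\ref{eq:dr}).
Write $x_S=\sum_{i\in S}a_ix_i$. For nonempty $S\subset T$, choose $g\in G_S$ by
(\ref{eq:net}) applied to $x_S$, and put $S'=T\cap H_{S,g}$. By (\ref{eq:small}),
\[
(1-L^{-2})\|x_S\|\le g(x)-g(x_{S'})-g(x_{T\setminus(S\cup S')})\le1+\|x_{S'}\|+R.
\]
By (\ref{eq:large}), $|S'|<\gamma|S|$. Repeat this with $S'$ in place of $S$. Since
$\gamma^{L^2}N\le1$, we reach the empty set after at most $L^2$ steps. Consequently
\[
\|x_S\|\le L^2(1-L^{-2})^{-L^2}(1+R)\le4L^2(1+R).
\]
Every change of signs of $x$ has the form $x-2x_S$. As $k\ge\sqrt N$, its norm is at
most $CL^4k/\sqrt N$.
\endpf

\noindent
{\bf Proof of Proposition \ref{pr:example}:} Put $\theta_j=1/q_j=2^{j-d-3}$ for
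$1\le j\le d+1$. Thus $\theta_{j+1}=2\theta_j$, $\theta_{d+1}=1/4$ and
$\theta_1+\dots+\theta_d<1/4$. View the coordinates of $X$ as the leaves of a rooted
tree of depth $d$ in which each inner vertex has $b$ children. Put $\|x\|_u=|x(u)|$
if $u$ is a leaf, and
\[
\|x\|_u=\Big(\sum_{v\ {\rm child\ of}\ u}\|x\|_v^{q_{j+1}}\Big)^{1/q_{j+1}}
\]
if $u$ has depth $j<d$. The norm of $X$ is $\|\cdot\|_o$, where $o$ is the root. We
have $\|x\|_u\le\|x\|\le b^{1/4}\|x\|_\infty$ for every $u$.

Let $u$ have depth $j<d$, and let $q=q_{j+1}$. All the exponents which occur in
$\|\cdot\|_u$ are at most $q$, and $q\ge2$. Khintchine's inequality in each
coordinate, followed by Minkowski's inequality at each level, gives for any vectors
$y_l$
\begin{equation}\label{eq:cotype}
\E\Big\|\sum_l\e_ly_l\Big\|_u\ge\frac12\Big\|\Big(\sum_l|y_l|^q\Big)^{1/q}\Big\|_u
\ge\frac12\Big(\sum_l\|y_l\|_u^q\Big)^{1/q}.
\end{equation}

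Let $(x_i)_{i\in I}$ be $K$-symmetric, with $|I|=2b^8$ and $\max\|x_i\|=1$. Put
$\Phi_u(S)=\max_\pm\|\sum_{i\in S}\pm x_i\|_u$, so that $\Phi=\Phi_o$. Each $\Phi_u$
is increasing and subadditive. For $u$ of depth $j<d$,
\begin{equation}\label{eq:children}
\Phi_u(S)\le b^{\theta_{j+1}}\max_{v\ {\rm child\ of}\ u}\Phi_v(S).
\end{equation}

For a leaf $u$ we have $\sum_ix_i(u)^2\le\sum_i|x_i(u)|\le\Phi(I)$. The standard
estimate for the maximum of $b^d$ Rademacher sums gives
\[
\Phi(I)\le KM(I)\le Kb^{1/4}\big(2\log(2b^d)\,\Phi(I)\big)^{1/2}.
\]
By the assumption on $K$, it follows that
\begin{equation}\label{eq:total}
\Phi(I)\le2K^2\sqrt b\,\log(2b^d)\le b.
\end{equation}

Put $s=db\le b^2$, $\lambda=\max_{|S|=s}\Phi(S)\ge1$, and
$\tau_j=2\lambda b^{-\theta_{j+1}}$ for $0\le j\le d$. Because the $\theta_j$ double,
\begin{equation}\label{eq:tau}
b^{\theta_{j+1}}\tau_{j+1}=\tau_j\quad\mbox{for }j<d.
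\end{equation}
We attach to every vertex $u$ an exceptional set $W_u\subset I$.

If $u$ is a leaf, let $W_u=\{i:|x_i(u)|>b^{-3}\}$. By (\ref{eq:total}),
$|W_u|\le b^4$. Moreover,
\begin{equation}\label{eq:leaf}
\Phi_u(A)\le sb^{-3}\le\tau_d\quad\mbox{if }|A|\le s\mbox{ and }A\cap W_u=\emptyset.
\end{equation}

If $u$ has depth $j<d$, let $W_u$ be the union of a maximal family of disjoint sets
$A\subset I$ with $|A|\le d$ and $\Phi_u(A)>\tau_j$. This family has fewer than $b$
members. Indeed, the union of $b$ of them would have at most $s$ elements, while by
(\ref{eq:cotype}) it would satisfy
$\Phi\ge\Phi_u>\frac12b^{\theta_{j+1}}\tau_j=\lambda$. Thus $|W_u|\le s$ and, by
maximality,
\begin{equation}\label{eq:inner}
\Phi_u(A)\le\tau_j\quad\mbox{if }|A|\le d\mbox{ and }A\cap W_u=\emptyset.
\end{equation}

For an inner vertex $u$, let $V_u$ be the union of the sets $W_v$ over the children
$v$ of $u$. Then $|V_u|\le b^5$. Choose $S$ uniformly among the $s$-element subsets
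of $I\setminus W_o$. As $|I\setminus W_o|\ge b^8$,
\[
{\rm Prob}(|S\cap V_u|\ge d)\le\binom sd\Big(\frac{b^5}{b^8}\Big)^d\le b^{-d}.
\]
There are fewer than $b^d$ inner vertices. So we may fix $S\subset I\setminus W_o$
with $|S|=s$ and $|S\cap V_u|<d$ for all of them.

We claim that every vertex $u$ of depth $j$ satisfies
\begin{equation}\label{eq:induct}
\Phi_u(S\setminus W_u)\le(d-j+1)\tau_j.
\end{equation}
For $j=d$ this is (\ref{eq:leaf}). Let $j<d$, and assume the claim at depth $j+1$.
The part of $S\setminus W_u$ inside $V_u$ contributes at most $\tau_j$, by
(\ref{eq:inner}). The rest is contained in $S\setminus W_v$ for every child $v$ of
$u$. By (\ref{eq:children}) and (\ref{eq:tau}), it contributes at most
$b^{\theta_{j+1}}(d-j)\tau_{j+1}=(d-j)\tau_j$. This proves (\ref{eq:induct}).

At the root we obtain $\Phi(S)\le(2d+2)b^{-\theta_1}\lambda$. On the other hand,
$\lambda\le K\Phi(S)$ by symmetry. Hence $K\ge b^{\theta_1}/(2d+2)$.
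\endpf

\section{Remarks}

\begin{re}\label{re:greedy}
The example excludes more than symmetry.
\end{re}
The proof of Proposition \ref{pr:example} used only that any two sums
$\sum_{i\in S}\pm x_i$ with the same number of terms have the same norm up to the
factor $K$. So the upper bound in Theorem \ref{thm:sym} holds for all sequences with
this property, in particular for sequences which are both unconditional and
democratic with bounded constants. Since the space is a Banach lattice, the order of
$\log\sym(n,K)$ would not change if we considered only spaces with a
$1$-unconditional basis.

\begin{re}\label{re:open}
The order of $\log\unc(n,K)$ for fixed $K$ remains open.
\end{re}
Theorems \ref{thm:unc} and \ref{thm:triple} place it between
$c\log n/\log\log\log n$ and $(\frac12+o(1))\log n$. The triple logarithm has a
single source: Proposition \ref{pr:systems}(i) is applied with $D$ of the order of
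the unconditional constant given by Proposition \ref{pr:subset}. We do not know
whether every $n$-dimensional space contains a $2$-unconditional sequence of length
$n^c$ for some absolute $c>0$. By Theorem \ref{thm:sym}, such sequences could not in
general be symmetric.

\end{document}
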